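\documentclass[12pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}{Remark}

\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\fix}{\mathrm{Fix}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\begin{document}
\title{Non-free actions of Kazhdan groups and embeddings into equivalence relations with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every countable measure-preserving equivalence relation on a non-atomic standard probability space is contained in an ergodic one with property (T), on the same space. This answers a question of Chifan, Drimbe and Ioana. Using absolutely non-free actions we show that the II$_1$ factor of the larger relation has property (T) as well. In fact, we construct a Kazhdan group with a free subgroup of infinite rank, such that every measure-preserving action of the subgroup extends to the whole group with no enlargement of the space. The same pair of groups works for actions on a countably infinite set and for unitary representations on $\ell^2(\N)$.
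\end{abstract}

\section{Introduction.}

This article has two aims. One is to settle the embedding problem for measured equivalence relations with property (T). The other is to show that the answer comes from a property of the group $\aut(X,\mu)$ of all measure-preserving transformations: any countable family of such transformations lies in a Kazhdan subgroup. Throughout, $(X,\mu)$ is a non-atomic standard probability space, and equivalence relations have countable classes and preserve the measure.

Property (T) is a strong restriction on a group, but it says nothing about its subgroups. By results of Olshanskii \cite{Ol} and Delzant \cite{De}, every countable group embeds into a Kazhdan group. Property (T) was defined for equivalence relations by Zimmer \cite{Zi} and for II$_1$ factors by Connes and Jones \cite{CJ}, and one can ask for embedding theorems in these two settings.

Chifan, Drimbe and Ioana \cite[Theorem A]{CDI} proved that every separable II$_1$ factor embeds into a II$_1$ factor with property (T). Their tool was the wreath-like products of \cite{CIOS}. They left open whether every equivalence relation $\mathcal R$ is contained in an ergodic equivalence relation with property (T); see the paragraph before Theorem D in \cite{CDI}. That theorem, the best earlier result known to us, gives a positive answer once $\mathcal R$ is replaced by $\mathcal R\times\Delta_Y$, where $\Delta_Y$ is the equality relation on a second non-atomic space $Y$. The extra space carries infinitely many commuting copies of $\mathcal R$, which the wreath-like construction needs. Since $\mathcal R\times\Delta_Y$ is never ergodic, the theorem does not decide the question for any ergodic $\mathcal R$.

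We answer the question positively in full generality. To obtain property (T) for the II$_1$ factor as well, we follow the way non-free actions are used by Dudko and Grigorchuk in \cite{DG18} and \cite{DG23}. When the fixed-point sets of an action are rich enough, the group alone generates the Murray-von Neumann-Krieger algebra of the orbit equivalence relation. In \cite{DG23} this is applied to amenable branch groups and yields a continuum of embeddings into the hyperfinite factor, distinguished by their characters. Applied to a Kazhdan group, the same principle yields factors with property (T). So it is enough to put the generators of $\mathcal R$, together with many transformations having large fixed-point sets, into one Kazhdan group of transformations. A device in \cite{DG23}, going back to Bencs and T\'oth \cite{BT}, is to translate by a Haar-random element of a compact group of automorphisms of a rooted tree. A similar random element appears, for a different purpose, in Proposition \ref{PropTree}.

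The Kazhdan group is built in two steps. First we write $X$ as a product of three spaces and show that every transformation of $X$ is a product of boundedly many transformations, each involving only two of the three coordinates. This finds inside $X$ the spare room that was added from outside in \cite{CDI}. Then we start from a group of elementary matrices, which has property (T) by a theorem of Ershov and Jaikin-Zapirain \cite{EJ}. We show that property (T) survives when we adjoin an involution that applies arbitrary given involutions at infinitely many places at once.

Several of the tricks have older relatives. Computing with a register whose initial content is unknown, and restoring it afterwards, is the idea of Ben-Or and Cleve \cite{BC} and of catalytic computation \cite{BCKLS}. Packing countably many elements into one and recovering them by commutators is classical \cite{NN}, \cite{Ga}. Deducing property (T) from fixed points of subgroups is in the tradition of Shalom \cite{Sh}. Other Kazhdan groups with self-similar features have appeared recently in \cite{CDI26} and \cite{FSS}; we do not use these results.

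Section \ref{SecPrelim} collects the background and ends with the statements of our results. The two steps are carried out in Sections \ref{SecGates} and \ref{SecGroup}. Section \ref{SecEmbeddings} treats equivalence relations and factors. Permutations and unitary operators are considered in the Appendix.

\section{Preliminaries.}\label{SecPrelim}

\subsection{Transformations and equivalence relations.}\label{SubsecTransf}

Null sets are ignored, and $\N=\{1,2,\ldots\}$. All non-atomic standard probability spaces are isomorphic, so we may choose a convenient model of $(X,\mu)$ in each proof. By an \emph{involution} we mean an element whose square is the identity; the identity itself is allowed. By a theorem of Ryzhikov \cite{Ry}, every element of $\aut(X,\mu)$ is a product of three involutions.

By Feldman and Moore \cite{FM}, every equivalence relation $\mathcal R$ is the orbit equivalence relation of a countable subgroup of $\aut(X,\mu)$. Its \emph{full group} $[\mathcal R]$ consists of all $T\in\aut(X,\mu)$ with $(Tx,x)\in\mathcal R$ for almost all $x$. The group $\aut(X,\mu)$ is Polish in the weak topology, and $[\mathcal R]$ is Polish in the uniform metric
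$$d(S,T)=\mu(\{x:Sx\neq Tx\}).$$
If $\mathcal O$ is a dense $G_\delta$ subset of a Polish group, then every element $T$ is a product of two elements of $\mathcal O$, because $T\mathcal O^{-1}$ meets $\mathcal O$.

Suppose that $X=\prod_{j\in\N}X_j$, where the $X_j$ are finite sets with at least two elements, equipped with the uniform measures. For $J\subset\N$ put $X_J=\prod_{j\in J}X_j$. The \emph{tail relation} $\mathcal E$ relates two points if they differ in finitely many coordinates. A transformation is \emph{finitary of level $N$} if it is the product of a permutation of $X_{[1,N]}$ and the identity on the other coordinates. Such a transformation is also finitary of every larger level. Finitary transformations are uniformly dense in $[\mathcal E]$ and weakly dense in $\aut(X,\mu)$. See \cite[Sections 1--3]{Ke} for these standard facts.

\subsection{Property (T).}\label{SubsecT}

A countable group has \emph{property (T)}, or is a \emph{Kazhdan group}, if each of its unitary representations with almost invariant vectors has a non-zero invariant vector. The property passes to quotients. By the Delorme--Guichardet theorem \cite[Theorem 2.12.4]{BHV}, it holds if and only if every action of the group by affine isometries of a real Hilbert space has a fixed point. Every Kazhdan group is a quotient of a torsion-free hyperbolic Kazhdan group (Cornulier \cite{Co}).

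For a unital ring $R$, the group $\EL_3(R)$ is generated by the elementary $3\times3$ matrices $e_{ij}(r)$, where $i\neq j$ and $r\in R$.

\begin{Th}[Ershov--Jaikin-Zapirain \cite{EJ}]\label{ThEJ}
If $R$ is a finitely generated associative unital ring, then $\EL_3(R)$ has property (T).
\end{Th}

An ergodic equivalence relation $\mathcal S$ has \emph{property (T)} if the following holds for every measurable cocycle $c$ from $\mathcal S$ to the unitary group of a separable Hilbert space (see \cite{Zi}, \cite{PV}). If there are measurable fields of unit vectors $\xi_n$ with $\|\xi_n(x)-c(x,y)\xi_n(y)\|\to0$ almost everywhere on $\mathcal S$, then there is a measurable field of unit vectors $\xi$ with $\xi(x)=c(x,y)\xi(y)$ almost everywhere on $\mathcal S$.

A II$_1$ factor $\mathcal M$ has \emph{property (T)} if there are a finite set $A\subset\mathcal M$ and $\delta>0$ with the following property \cite{CJ}. Every Hilbert $\mathcal M$-bimodule having a unit vector $\xi$ with $\|a\xi-\xi a\|<\delta$ for all $a\in A$ has a non-zero vector commuting with $\mathcal M$.

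\subsection{Non-free actions and the Krieger algebra.}\label{SubsecNonfree}

Let a countable group $G$ act on $(X,\mu)$ preserving the measure, with orbit equivalence relation $\mathcal S$. The groupoid representation of $G$ on $L^2(\mathcal S)$ is given by $(\pi(g)f)(x,y)=f(g^{-1}x,y)$. Let $\mathcal M_\pi$ be the von Neumann algebra it generates. The Krieger algebra $\mathcal M_{\mathcal S}$, often denoted by $L(\mathcal S)$, is generated by $\mathcal M_\pi$ and by $L^\infty(X,\mu)$, acting in the first variable. It depends only on $\mathcal S$, and it has a faithful normal trace with $\tr(\pi(g))=\mu(\fix(g))$. The subalgebra $L^\infty(X,\mu)$ is a Cartan subalgebra; in particular, it is maximal abelian. If $\mathcal S$ is ergodic, then $\mathcal M_{\mathcal S}$ is a II$_1$ factor \cite{FM}.

\begin{Def}[\cite{DG18}]
The action is \emph{absolutely non-free} if the sets $\fix(g)$, $g\in G$, are dense in the measure algebra of $(X,\mu)$.
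\end{Def}

For an ergodic absolutely non-free action one has $\mathcal M_\pi=\mathcal M_{\mathcal S}$; see \cite{DG18} and \cite[Section 2]{DG23}. We need only the following case, and include its short proof.

\begin{Lm}\label{LmNonfree}
Let $X=\{0,1\}^\N$, and suppose that the image of $G$ in $\aut(X,\mu)$ contains all finitary transformations. Then the action is ergodic and absolutely non-free, and $\mathcal M_\pi=\mathcal M_{\mathcal S}$.
\end{Lm}
\begin{proof}
Ergodicity is the zero-one law. Let $A\subset X$ depend only on the first $N$ coordinates. For $n>N$ let $g_n\in G$ fix the points of $A$ and flip the $n$th coordinate of all other points. Then $\fix(g_n)=A$, which gives absolute non-freeness. Further, $\pi(g_n)=\mathbf 1_A+v_n$, where the partial isometries $v_n$ correspond to pairwise disjoint graphs in $\mathcal S$. They are orthogonal with respect to the trace, so they tend to zero weakly. Hence $\mathbf 1_A\in\mathcal M_\pi$, and these projections generate $L^\infty(X,\mu)$.
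\end{proof}

\subsection{The main results.}\label{SubsecMain}

We begin with the statement about groups of transformations.

\begin{Th}\label{ThMain}
There exist a torsion-free hyperbolic Kazhdan group $\Gamma$ and a free subgroup $F<\Gamma$ of countably infinite rank such that every homomorphism $F\to\aut(X,\mu)$ extends to a homomorphism $\Gamma\to\aut(X,\mu)$. In particular, every countable subgroup of $\aut(X,\mu)$ is contained in a Kazhdan subgroup of $\aut(X,\mu)$.
\end{Th}

Combined with Lemma \ref{LmNonfree}, this answers the question from \cite{CDI}.

\begin{Th}\label{ThRelations}
Let $\mathcal R$ be a countable measure-preserving equivalence relation on $(X,\mu)$. There is an ergodic countable measure-preserving equivalence relation $\mathcal S\supset\mathcal R$ on $(X,\mu)$ such that:
\begin{itemize}
\item[$1.$] $\mathcal S$ is the orbit equivalence relation of an absolutely non-free action of $\Gamma$;
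\item[$2.$] both $\mathcal S$ and the II$_1$ factor $\mathcal M_{\mathcal S}$ have property (T).
\end{itemize}
Moreover, there are $2^{\aleph_0}$ such relations $\mathcal S$ with pairwise non-isomorphic factors $\mathcal M_{\mathcal S}$.
\end{Th}

In the wreath-like construction of \cite{CDI} the embedded factor has a large relative commutant. Here the opposite happens.

\begin{Co}\label{CoIrreducible}
If $\mathcal R$ is ergodic, then $\mathcal M_{\mathcal R}$ is a subfactor with trivial relative commutant in a II$_1$ factor with property (T), and the two factors have a common Cartan subalgebra. This applies to the crossed product $L^\infty(X,\mu)\rtimes\Lambda$ of every free ergodic measure-preserving action of a countable group $\Lambda$.
\end{Co}

Theorem \ref{ThMain} rests on a generation result. Let $X=Y_1\times Y_2\times Y_3$ be a product of three non-atomic standard probability spaces. A \emph{gate of type $k$} is a transformation that is the product of the identity on $Y_k$ and a measure-preserving transformation of the product of the other two spaces. Thus a gate of type $k$ neither reads nor changes the $k$th coordinate.

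\begin{Th}\label{ThGates}
Every element of $\aut(Y_1\times Y_2\times Y_3)$ is a product of at most $84$ gates.
\end{Th}

Finally, the same groups serve two other kinds of representations.

\begin{Th}\label{ThOther}
The pair $F<\Gamma$ in Theorem \ref{ThMain} can be chosen so that, in addition, every homomorphism from $F$ to $\sym(\N)$ or to the unitary group $U(\ell^2(\N))$ extends to a homomorphism from $\Gamma$ to the same group.
\end{Th}

\begin{Rem}
The actions we construct are far from free. We do not know whether every free action of a countable group is the restriction of a free action of a Kazhdan group. Also, the factors in \cite[Theorem D]{CDI} have trivial outer automorphism group and trivial fundamental group. We make no such claim about $\mathcal M_{\mathcal S}$.
\end{Rem}

\section{On products of gates: the proof of Theorem \ref{ThGates}.}\label{SecGates}

In this section $X=\prod_{j\in\N}X_j$ with $|X_j|=(j+1)!$. Partition $\N$ into three infinite sets $A_1,A_2,A_3$, and identify $Y_k$ with $X_{A_k}$.

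We say that $T\in\aut(X,\mu)$ \emph{omits} a set $J\subset\N$ if $T=T'\times\id$ with respect to $X=X_{\N\setminus J}\times X_J$. Then $T$ also omits every subset of $J$. We call $T$ \emph{thin} if it omits some infinite set.

\begin{Lm}\label{LmThin}
A thin transformation is a product of three gates.
\end{Lm}
\begin{proof}
Let $T$ omit an infinite set $J$. After shrinking $J$ and renumbering the sets $A_k$, we may assume that $J\subset A_1$. Choose isomorphisms of probability spaces $X_J\to X_{A_1}$ and $X_{(A_1\cup A_2)\setminus J}\to X_{A_2}$. Together they define a gate $h$ of type $3$, and $hTh^{-1}$ is a gate of type $1$.
\end{proof}

It remains to write every transformation as a product of $28$ thin ones.

\subsection{Automorphisms of rooted trees.}

A sequence $0=N_0<N_1<N_2<\ldots$ divides $\N$ into the \emph{blocks} $B_n=(N_{n-1},N_n]$. It also defines a spherically homogeneous rooted tree with $n$th level $X_{[1,N_n]}$ and with boundary $X$. An automorphism of this tree acts on each $X_{B_n}$ by a permutation that depends only on the coordinates in the earlier blocks. It preserves $\mu$, and it remains an automorphism if $(N_n)$ is replaced by a subsequence. By a \emph{tree automorphism} we mean a transformation of this kind for some sequence $(N_n)$.

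\begin{Prop}\label{PropTree}
Every tree automorphism $S$ is a product of $8$ thin transformations.
\end{Prop}
\begin{proof}
Passing to a subsequence, we may assume that
\begin{equation}\label{EqGrowth}
N_{n+1}\geqslant |X_{[1,N_n]}|+2\quad\text{for all }n\geqslant0.
\end{equation}
In particular, each block has at least two elements. Let $S''x$ be obtained from $x$ by replacing its even blocks with those of $Sx$. Then $S''$ is an automorphism of the same tree which changes only even blocks, and $S(S'')^{-1}$ changes only odd blocks. So it suffices to write $S$ as a product of $4$ thin transformations when $S$ changes only the blocks $B_n$ with $n\in\Theta$, where $\Theta$ is the set of odd or the set of even positive integers.

Put $Z=\prod_{n\in\Theta}X_{B_n}$ and $E=\prod_{n\notin\Theta}X_{B_n}$. Let $W$ be the profinite group of all automorphisms of the rooted tree whose levels are the sets
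$$Z_n=\prod_{m\in\Theta,\ m\leqslant n}X_{B_m},\qquad n\in\Theta.$$
Let $W_n$ be the image of $W$ in $\sym(Z_n)$, and let $W_n$ be trivial for $n\leqslant0$. On $X=E\times Z$ we have
$$S(e,z)=(e,S_ez),\qquad S_e\in W.$$
The image $S_{e,n}$ of $S_e$ in $W_n$ depends only on the coordinates of $e$ with index at most $N_n$.

We now read off a Haar-random element $\beta(e)\in W$ from a sparse set of coordinates of $e$. For $n\in\Theta$ let $r_n$ be the coordinate of $e$ with index $N_{n+1}$. It takes $(N_{n+1}+1)!$ values. By \eqref{EqGrowth} this number is divisible by $|W_n|$, and hence by the size of the fibers of the map $W_n\to W_{n-2}$. So we can choose inductively maps $\beta_n:E\to W_n$, $n\in\Theta$, such that:
\begin{itemize}
\item $\beta_n(e)$ depends only on the coordinates $r_m$ with $m\leqslant n$;
\item if $r_n$ runs through its values and the other coordinates are fixed, then $\beta_n(e)$ runs through the fiber over $\beta_{n-2}(e)$ and takes each value equally often.
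\end{itemize}
Together they define a continuous map $\beta:E\to W$.

Next we construct a measure-preserving homeomorphism $C$ of $E$ with
\begin{equation}\label{EqCoboundary}
\beta(Ce)=S_e\,\beta(e)\quad\text{for all }e\in E.
\end{equation}
It changes only the coordinates $r_n$. It replaces $r_n$ by $r_n'=\kappa_n(r_n)$, where the permutation $\kappa_n$ depends on the coordinates of $e$ with index at most $N_n$. Any map of this triangular form is a measure-preserving homeomorphism.

Suppose that the $\kappa_m$ with $m<n$ have been chosen and that \eqref{EqCoboundary} holds in $W_{n-2}$. Fix the coordinates of $e$ with index at most $N_n$. This fixes $S_{e,n}$ and all $r_m,r'_m$ with $m<n$. As $r_n$ varies, $S_{e,n}\beta_n(e)$ takes equally often each value in the fiber over
$$S_{e,n-2}\,\beta_{n-2}(e)=\beta_{n-2}(Ce).$$
As $r_n'$ varies, $\beta_n(Ce)$ does the same. So some permutation $\kappa_n$ makes \eqref{EqCoboundary} hold in $W_n$. This completes the construction of $C$.

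Extend $C$ to $X$ by $C(e,z)=(Ce,z)$, and put $D(e,z)=(e,\beta(e)z)$. The transformation $C$ omits all coordinates of $Z$. The transformation $D$ omits all coordinates of $E$ other than the $r_n$, and there are infinitely many of these. So both are thin. By \eqref{EqCoboundary},
$$C^{-1}DCD^{-1}(e,z)=\big(e,\beta(Ce)\beta(e)^{-1}z\big)=S(e,z).\qedhere$$
\end{proof}

\subsection{The full group of the tail relation.}

\begin{Prop}\label{PropFull}
Every element of $[\mathcal E]$ is a product of $6$ thin transformations.
\end{Prop}
\begin{proof}
Put $\delta_N=2^{-N}/|X_{[1,N+1]}|$. Let $\mathcal O$ be the set of $T\in[\mathcal E]$ such that, for infinitely many $N$, there is a finitary $P$ of level $N$ with $d(T,P)<\delta_N$. This is a $G_\delta$ set, and it is dense because it contains all finitary transformations. So it suffices to write each $T\in\mathcal O$ as a product of $3$ thin transformations.

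Choose integers $N_1,N_2,\ldots$ with $N_n\geqslant N_{n-1}+2$ and finitary $P_n$ of level $N_n$ with $d(T,P_n)<\delta_{N_n}$. Put $U_1=X$. For $n\geqslant2$ let $U_n$ be the set of points that agree, in all coordinates of index greater than $N_{n-1}+1$, with some $x$ satisfying $P_nx\neq P_{n-1}x$. Then $U_n$ depends only on the coordinates with index in $[N_{n-1}+2,N_n]$, and
$$\mu(U_n)\leqslant |X_{[1,N_{n-1}+1]}|\cdot2\delta_{N_{n-1}}=2^{1-N_{n-1}}.$$
By the Borel--Cantelli lemma, the sets
$$\Omega_n=U_n\setminus\bigcup_{m>n}U_m,\qquad n\geqslant1,$$
form a partition of $X$. They have three properties.

First, on $\Omega_n$ we have $P_m=P_n$ for all $m\geqslant n$, and hence $T=P_n$.

Second, $\Omega_n$ is $P_n$-invariant. Indeed, for $m>n$ the set $U_m$ depends only on coordinates that $P_n$ does not change. For the same reason $X\setminus U_n$ is $P_{n-1}$-invariant when $n\geqslant2$. Since $P_n=P_{n-1}$ on this set, it is $P_n$-invariant too.

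Third, no $\Omega_n$ depends on the coordinates in $J=\{N_m+1:m\in\N\}$.

Partition $J$ into infinite sets $J_1,J_2,J_3$, and put $J_{1,n}=\{j\in J_1:j>N_n\}$. Choose isomorphisms $X_{J_{1,n}}\to X_{J_1}$ and $X_{(J_1\cup J_2)\setminus J_{1,n}}\to X_{J_2}$. Together they define $h_n\in\aut(X,\mu)$ which omits $\N\setminus(J_1\cup J_2)$. Since $P_n$ omits $J_{1,n}$, the conjugate $h_nP_nh_n^{-1}$ omits $J_1$.

By the third property $h_n$ preserves $\Omega_n$. So there is $H\in\aut(X,\mu)$ equal to $h_n$ on $\Omega_n$ for every $n$. By the first two properties, $HTH^{-1}$ equals $h_nP_nh_n^{-1}$ on $\Omega_n$. Using the third property again, we see that $H$ omits $J_3$ and that $HTH^{-1}$ omits $J_1$. Hence $T=H^{-1}(HTH^{-1})H$ is a product of $3$ thin transformations.
\end{proof}

\subsection{The general case.}

\begin{Prop}\label{PropGeneric}
There is a dense $G_\delta$ subset of $\aut(X,\mu)$ each element of which is the product of an element of $[\mathcal E]$ and a tree automorphism.
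\end{Prop}
\begin{proof}
For $T\in\aut(X,\mu)$ and a permutation $P$ of $X_{[1,N]}$, put
$$\Delta(T,P)=\{x:(Tx)_{[1,N]}\neq P(x_{[1,N]})\}.$$
The measure of this set is weakly continuous in $T$. Consider all $T$ such that, for infinitely many $N$, some permutation $P$ of $X_{[1,N]}$ satisfies $\mu(\Delta(T,P))<2^{-N}$. They form a $G_\delta$ set which contains all finitary transformations and is therefore dense.

Let $T$ belong to this set. Choose corresponding integers $N_1<N_2<\ldots$ and permutations $P_n$, and put $\Delta_n=\Delta(T,P_n)$. Fix $n\geqslant2$ and $u\in X_{[1,N_{n-1}]}$. Consider those $v\in X_{B_n}$ for which $P_n(u,v)$ has the form $(P_{n-1}u,v')$. On these $v$ the map $v\mapsto v'$ is injective, so it extends to a permutation $\rho_u$ of $X_{B_n}$.

Let $S$ be the tree automorphism that applies $P_1$ to the first block of $x$ and, for $n\geqslant2$, applies $\rho_u$ to the $n$th block, where $u=x_{[1,N_{n-1}]}$. If $x\notin\Delta_{n-1}\cup\Delta_n$, then $Sx$ and $Tx$ have the same $n$th block. By the Borel--Cantelli lemma, $(Tx,Sx)\in\mathcal E$ for almost all $x$. Thus $TS^{-1}\in[\mathcal E]$.
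\end{proof}

Every transformation is a product of two elements of this dense $G_\delta$ set. By Propositions \ref{PropTree} and \ref{PropFull}, it is a product of $2(6+8)=28$ thin transformations. By Lemma \ref{LmThin}, it is a product of $84$ gates. This proves Theorem \ref{ThGates}.

\section{On the Kazhdan group $\Gamma$: the proof of Theorem \ref{ThMain}.}\label{SecGroup}

\subsection{A criterion for property (T).}

\begin{Lm}\label{LmCriterion}
Let a countable group $G$ be generated by a Kazhdan subgroup $L$ and an infinite subgroup $K$. Assume that
\begin{itemize}
\item[$a)$] any two non-identity elements of $K$ are conjugate by an element of $L$;
\item[$b)$] $L$ is generated by elements each of which commutes with infinitely many elements of $K$.
\end{itemize}
Then $G$ has property (T).
\end{Lm}
\begin{proof}
Let $G$ act by affine isometries of a real Hilbert space, and let $\xi$ be a point fixed by $L$. By $a)$, the distance $\|k\xi-\xi\|$ has the same value $\rho$ for all $k\in K\setminus\{1\}$. Hence $\|k\xi-l\xi\|=\rho$ for all distinct $k,l\in K$. For a finitely supported family of real numbers $(\lambda_k)$ with sum zero, this gives
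$$\Big\|\sum_k\lambda_k\,k\xi\Big\|^2=-\frac12\sum_{k,l}\lambda_k\lambda_l\|k\xi-l\xi\|^2=\frac{\rho^2}{2}\sum_k\lambda_k^2.$$
For a finite non-empty set $A\subset K$ put $\xi_A=|A|^{-1}\sum_{k\in A}k\xi$. Then
$$\|\xi_A-\xi_B\|^2\leqslant\frac{\rho^2}{2}\Big(\frac1{|A|}+\frac1{|B|}\Big).$$
So there is a point $\eta$ such that $\xi_{A_n}\to\eta$ for \emph{every} sequence of finite sets with $|A_n|\to\infty$.

Since $k\xi_A=\xi_{kA}$, the point $\eta$ is fixed by $K$. Suppose that $g\in L$ commutes with infinitely many elements of $K$, and choose the sets $A_n$ among these elements. Then $g$ fixes each $\xi_{A_n}$, and so it fixes $\eta$. By $b)$, the point $\eta$ is fixed by $L$, and hence by $G$.
\end{proof}

\subsection{The linear part.}

Let $Q=\Z[\frac12]\cap[0,1)$; intervals below are intervals in $Q$. A \emph{dyadic set} is a finite union of intervals $[p,q)$ with dyadic rational endpoints. Thompson's group $V$ is a finitely generated group of permutations of $Q$; see \cite{CFP}. It acts transitively on the dyadic sets other than $\varnothing$ and $Q$. Indeed, two such sets can be cut into the same number of standard dyadic intervals, and so can their complements. Put
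$$Q_1=[0,\tfrac14),\qquad Q_2=[\tfrac14,\tfrac12),\qquad Q_3=[\tfrac12,1).$$

Let $\Sigma=Q\times\Z\times\Z$. We call its elements \emph{sites}, and put $o=(0,0,0)$. Let $I=\Sigma\times\N$, and let $I_k\subset I$ consist of the elements with first entry in $Q_k$. In this section $X=\F_2^I$ with the Haar measure, where $\F_2$ is the field with two elements. We use two decompositions:
$$X=Y^\Sigma\ \text{ with }\ Y=\F_2^\N,\qquad X=Y_1\times Y_2\times Y_3\ \text{ with }\ Y_k=\F_2^{I_k}.$$
A permutation $p$ of $I$ acts on $X$ by moving the entry at $i$ to the place $p(i)$. A permutation of $\Sigma$ is regarded as a permutation of $I$ that preserves the last entry. We fix the following finite list of permutations:
\begin{itemize}
\item a finite generating set of $V$, acting on the first entry of a site;
\item the permutation $a$ which sends $(0,0,m)$ to $(0,0,m+1)$ for all $m$ and fixes all other sites;
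\item the permutation $b:(q,n,m)\mapsto(q,n+1,m)$;
\item for $k=1,2,3$, a permutation $c_k$ of $I$ which maps $\{o\}\times\N$ onto $I\setminus I_k$.
\end{itemize}

Identify each $I_k$ with $\N$. Let $\mathfrak M$ be the ring of $\N\times\N$ matrices over $\F_2$ with finitely many non-zero entries in each row and each column. The group $\EL_3(\mathfrak M)$ acts faithfully on $X$ by continuous group automorphisms, so it preserves $\mu$. If $\{i,j,k\}=\{1,2,3\}$, then $e_{ij}(r)$ acts as a gate of type $k$.

\begin{Lm}\label{LmLinear}
Any finite set of permutations of $I$ is contained in $\EL_3(R)$ for some finitely generated unital subring $R\subset\mathfrak M$.
\end{Lm}
\begin{proof}
It suffices to show that each permutation lies in $\EL_3(\mathfrak M)$. Every permutation is a product of two involutions. Every involution of $I$ is a product of at most six involutions $(A\;B)$, each of which exchanges two disjoint sets $A\subset I_i$ and $B\subset I_j$ along a bijection.

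If $i\neq j$, the exchange is performed by three elementary matrices: add $x_A$ to $x_B$, then $x_B$ to $x_A$, and then $x_A$ to $x_B$. If $i=j$, choose a set $B'$ of the same cardinality in another part $I_l$. Then $(A\;B)=(A\;B')(B\;B')(A\;B')$ for suitable bijections.
\end{proof}

Apply the lemma to our list and put $L=\EL_3(R)$. By Theorem \ref{ThEJ}, $L$ is a Kazhdan group. It contains $V$, $a$, $b$, $c_1$, $c_2$ and $c_3$.

\subsection{The group and its actions.}\label{SubsecActions}

The dyadic subsets of $[0,\frac34)$ form a group under symmetric difference. Write it multiplicatively as $K=\{g_U\}$. Let $\Gamma_0$ be the quotient of the free product $L*K$ by the relations
\begin{align}
vg_Uv^{-1}&=g_{vU}&&\text{for }v\in V\text{ and }U,\,vU\subset[0,\tfrac34),\label{EqRel1}\\
e_{ij}(r)\,g_U&=g_U\,e_{ij}(r)&&\text{for }r\in R,\ U\subset Q_k\cap[0,\tfrac34),\ \{i,j,k\}=\{1,2,3\}.\label{EqRel2}
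\end{align}

Let $\mathbf t=(t_n)_{n\in\Z}$ be any sequence of involutions in $\aut(Y)$. Let $g_U$ act on $X=Y^\Sigma$ by applying $t_n$ at every site $(q,n,m)$ with $q\in U$ and $m\geqslant0$, and the identity at all other sites. Since $t_n^2=\id$, this is a measure-preserving action of $K$. Relation \eqref{EqRel1} holds because $v$ changes only the first entry of a site. Relation \eqref{EqRel2} holds because there $g_U$ involves only $Y_k$, while $e_{ij}(r)$ is a gate of type $k$. We obtain a homomorphism
$$\alpha_{\mathbf t}:\Gamma_0\to\aut(X,\mu).$$
It is injective on $L$. It is also injective on $K$ if some $t_n$ is not the identity. So $L$ and $K$ are subgroups of $\Gamma_0$.

By \eqref{EqRel1} and the transitivity of $V$, condition $a)$ of Lemma \ref{LmCriterion} holds. Each set $Q_k\cap[0,\frac34)$ has infinitely many dyadic subsets, so \eqref{EqRel2} gives condition $b)$. Hence $\Gamma_0$ has property (T).

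We now recover the individual involutions $t_n$. Define elements of $\Gamma_0$ by
$$f_n=b^{-n}g_{Q_1}b^n,\qquad s_n=f_n\,af_na^{-1},\qquad \gamma_n=c_ks_nc_k^{-1},$$
where $k\in\{1,2,3\}$ and $k\equiv n\pmod3$. Under $\alpha_{\mathbf t}$, both $f_n$ and $af_na^{-1}$ act by an involution at each site, and they agree outside the line $\{(0,0,m):m\in\Z\}$. On this line $f_n$ applies $t_n$ at the sites with $m\geqslant0$, and $af_na^{-1}$ applies $t_n$ at the sites with $m\geqslant1$. So $s_n$ applies $t_n$ at the site $o$ and does nothing else.

By the choice of $c_k$, it follows that $\alpha_{\mathbf t}(\gamma_n)$ is a gate of type $k$ which depends only on $t_n$. As $t_n$ varies, it runs through all gates of type $k$ that are involutions.

Put $M=512$; this value also covers the Appendix. Define
$$w_p=\gamma_{3Mp+1}\,\gamma_{3Mp+2}\cdots\gamma_{3M(p+1)},\qquad p=0,1,2,\ldots$$
By Theorem \ref{ThGates} and Ryzhikov's theorem, every element of $\aut(X,\mu)$ is a product of at most $3\cdot84\leqslant M$ gates that are involutions. Inserting identities, we can write it as a product of exactly $3M$ such gates, of types $1,2,3,1,2,3,\ldots$ in this order. Different elements $w_p$ involve disjoint sets of indices. Therefore, for every sequence $(T_p)$ in $\aut(X,\mu)$ there is $\mathbf t$ such that
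\begin{equation}\label{EqUniversal}
\alpha_{\mathbf t}(w_p)=T_p\quad\text{for all }p\geqslant0.
\end{equation}
The group $\aut(X,\mu)$ contains a free group of infinite rank, acting for instance by a Bernoulli shift. So the elements $w_p$ freely generate a subgroup of $\Gamma_0$. By \eqref{EqUniversal}, every homomorphism from this subgroup to $\aut(X,\mu)$ extends to $\Gamma_0$.

Finally, let $\Gamma$ be a torsion-free hyperbolic Kazhdan group that maps onto $\Gamma_0$ (see Subsection \ref{SubsecT}). Choose lifts of the elements $w_p$, denote them by $w_p$ again, and let $F<\Gamma$ be the subgroup they generate. They are free generators of $F$, and the pair $F<\Gamma$ has the required extension property. Every countable subgroup of $\aut(X,\mu)$ is an image of $F$, so it lies in an image of $\Gamma$. This proves Theorem \ref{ThMain}.

\section{Embeddings into relations and factors with property (T).}\label{SecEmbeddings}

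\begin{proof}[Proof of Theorem \ref{ThRelations}]
Identify $X$ with $\{0,1\}^\N$ and fix $s\in(0,1)$. Choose $T_0\in\aut(X,\mu)$ with $\mu(\fix(T_0))=s$. Let the sequence $T_1,T_2,\ldots$ list all finitary transformations and all elements of a countable group whose orbit equivalence relation is $\mathcal R$. By Theorem \ref{ThMain}, there is an action of $\Gamma$ in which $w_p$ acts as $T_p$ for every $p$. Let $\mathcal S=\mathcal S_s$ be its orbit equivalence relation, and let $\pi=\pi_s$ be its groupoid representation. Then $\mathcal R\subset\mathcal S$. By Lemma \ref{LmNonfree}, the action is ergodic and absolutely non-free, and $\pi(\Gamma)$ generates the II$_1$ factor $\mathcal M_{\mathcal S}$.

Part $2$ now follows by the standard arguments of \cite{Zi} and \cite{CJ}, which we recall. Let $c$ be a unitary cocycle of $\mathcal S$ with almost invariant fields of unit vectors. The formula
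$$(\gamma\xi)(x)=c(x,\gamma^{-1}x)\,\xi(\gamma^{-1}x)$$
defines a unitary representation of $\Gamma$ on the square-integrable fields. It has almost invariant vectors, by dominated convergence. So it has a non-zero invariant field. The norm of this field is constant by ergodicity, and hence $\mathcal S$ has property (T).

Next, let $(A,\delta)$ be a Kazhdan pair for $\Gamma$, with $A$ finite. On any Hilbert $\mathcal M_{\mathcal S}$-bimodule, $\Gamma$ acts by $\xi\mapsto\pi(\gamma)\xi\pi(\gamma)^*$. If a unit vector commutes with $\pi(A)$ up to $\delta$, then some non-zero vector commutes with $\pi(\Gamma)$. This vector commutes with $\mathcal M_\pi=\mathcal M_{\mathcal S}$. Hence $\mathcal M_{\mathcal S}$ has property (T).

For the last assertion we combine the characters $\tr\circ\pi_s$, which are distinct since $\tr(\pi_s(w_0))=s$, with the separability argument used in \cite{Oz}. Suppose that $\mathcal M_{\mathcal S_s}$ is isomorphic to one factor $\mathcal M$ for uncountably many $s$. Regard the corresponding $\pi_s$ as homomorphisms into the unitary group of $\mathcal M$. The space $L^2(\mathcal M)$ is separable, so there are $s\neq s'$ with $\|\pi_s(\gamma)-\pi_{s'}(\gamma)\|_2<\delta$ for all $\gamma\in A$. Then the representation $\xi\mapsto\pi_s(\gamma)\xi\pi_{s'}(\gamma)^*$ on $L^2(\mathcal M)$ has a non-zero invariant vector. Its polar decomposition gives a non-zero partial isometry $v\in\mathcal M$ with $\pi_s(\gamma)v=v\pi_{s'}(\gamma)$ for all $\gamma$.

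Both representations generate the factor $\mathcal M$, so $vv^*=v^*v=1$. Taking traces at $w_0$ we get $s=s'$, a contradiction. Thus each isomorphism class occurs for only countably many $s$, and there are $2^{\aleph_0}$ classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoIrreducible}]
Take $\mathcal S$ as in Theorem \ref{ThRelations}. Then $L^\infty(X,\mu)\subset\mathcal M_{\mathcal R}\subset\mathcal M_{\mathcal S}$, and $L^\infty(X,\mu)$ is a Cartan subalgebra of both factors. An element of $\mathcal M_{\mathcal S}$ commuting with $\mathcal M_{\mathcal R}$ lies in $L^\infty(X,\mu)$ and is $\mathcal R$-invariant, so it is a scalar. The crossed product of a free action is the Krieger algebra of its orbit equivalence relation.
\end{proof}

\section{Appendix: proof of Theorem \ref{ThOther}.}

We treat both cases at once. For a countable set $\Omega$, let $\mathcal G(\Omega)$ denote either $\sym(\Omega)$ throughout or $U(\ell^2(\Omega))$ throughout. Permutations are regarded as unitary operators. For $\Omega'\subset\Omega$ we embed $\mathcal G(\Omega')$ into $\mathcal G(\Omega)$ by extending by the identity. The next lemma is well known; for permutations it goes back to \cite{DNT}.

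\begin{Lm}\label{LmGlue}
Let $\Omega=A\cup B$ be countable, with $A\cap B$ infinite. Then every $u\in\mathcal G(\Omega)$ is a product of four elements of $\mathcal G(A)\cup\mathcal G(B)$.
\end{Lm}
\begin{proof}
Choose inductively an orthonormal sequence $\xi_1,\eta_1,\xi_2,\eta_2,\ldots$ in $\ell^2(A\cap B)$ with $u\xi_k\perp\eta_l$ for all $k,l$. In the case of permutations, choose basis vectors. Let $H'$ and $H''$ be the closed spans of the $\xi_k$ and of the $\eta_l$. Each choice below is possible because the subspaces involved have infinite dimension and infinite codimension.

Take $v_1\in\mathcal G(A)$ with $v_1H''=H''\oplus\ell^2(A\setminus B)$. Then $v_1uH'$ lies in $\ell^2(B)\ominus H''$. Take $v_2\in\mathcal G(B)$ such that $v_2v_1u$ is the identity on $H'$. Take $v_3\in\mathcal G(B)$ with $v_3H'=H'\oplus\ell^2(B\setminus A)$. Then $v_4=v_3v_2v_1uv_3^{-1}$ lies in $\mathcal G(A)$, and $u=v_1^{-1}(v_3v_2)^{-1}v_4v_3$.
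\end{proof}

Let $X^0$, $Y^0$ and $Y^0_k$ be the sets of finitely supported vectors in the spaces $X$, $Y$ and $Y_k$ of Section \ref{SecGroup}. They are countably infinite. Put $\mathcal G=\mathcal G(X^0\setminus\{0\})$, which is isomorphic to $\mathcal G(\N)$. We have
$$\ell^2(X^0)=\ell^2(Y_1^0)\otimes\ell^2(Y_2^0)\otimes\ell^2(Y_3^0).$$
A \emph{gate of type $k$} now means the tensor product of the identity on $\ell^2(Y^0_k)$ with an element of $\mathcal G((Y_i^0\times Y_j^0)\setminus\{0\})$, where $\{i,j,k\}=\{1,2,3\}$.

\begin{Lm}\label{LmDiscreteGates}
Every element of $\mathcal G$ is a product of at most $512$ gates that are involutions.
\end{Lm}
\begin{proof}
Identify each $Y_k^0$ with $Y^0$, preserving $0$, and fix $y\in Y^0\setminus\{0\}$. Partition $Y^0$ into infinite sets $D_m$, $m\in\Z$, with $0\notin D_0$. Let $q$ be a permutation with $qD_m=D_{m+1}$. For $t\in\mathcal G(D_0)$ put $p=\prod_{m\geqslant0}q^mtq^{-m}$; the factors have disjoint supports. Then $pqp^{-1}q^{-1}=t$.

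Consider the gate that applies $p$ to the first coordinate when the second equals $y$, and the gate that applies $q$ to the first coordinate when the third equals $y$. Their commutator acts as $t$ on $D_0\times\{y\}\times\{y\}$ and trivially elsewhere. So every element of $\mathcal G(D_0\times\{y\}\times\{y\})$ is a product of $4$ gates.

Put $P=(Y^0\times Y^0)\setminus\{0\}$, and let $D\subset P$ be infinite with infinite complement. A permutation gate of type $3$ maps $D_0\times\{y\}\times\{y\}$ onto $Y^0\times D_0\times\{y\}$. A permutation gate of type $1$ maps the latter set onto $Y^0\times D$. So every element of $\mathcal G(Y^0\times D)$ is a product of $8$ gates.

The set $P$ is a union of two such sets $D$ with infinite intersection. By Lemma \ref{LmGlue}, $32$ gates suffice for $\mathcal G(Y^0\times P)$, and by symmetry for $\mathcal G(P\times Y^0)$. The sets $Y^0\times P$ and $P\times Y^0$ cover $X^0\setminus\{0\}$ and have infinite intersection. So $128$ gates suffice for $\mathcal G$. Finally, a permutation is a product of two involutions, and a unitary operator on an infinite-dimensional Hilbert space is a product of four \cite{HK}.
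\end{proof}

The matrices in $L$ are column-finite, so $L$ permutes $X^0\setminus\{0\}$ and is a subgroup of $\mathcal G$. The space $\ell^2(X^0)$ is the infinite tensor product, over all sites, of copies of $\ell^2(Y^0)$ with respect to the basis vector $\delta_0$. Let $\mathbf t=(t_n)$ be a sequence of involutions in $\mathcal G(Y^0\setminus\{0\})$. They fix $\delta_0$. Hence the tensor product of the $t_n$ over the sites $(q,n,m)$ with $q\in U$ and $m\geqslant0$ is a well-defined element of $\mathcal G$.

Relations \eqref{EqRel1} and \eqref{EqRel2} hold for the same reasons as in Subsection \ref{SubsecActions}, so we get a homomorphism $\alpha_{\mathbf t}:\Gamma_0\to\mathcal G$. The computation of $\alpha_{\mathbf t}(\gamma_n)$ is unchanged. By Lemma \ref{LmDiscreteGates}, the equalities \eqref{EqUniversal} can be achieved for every sequence $(T_p)$ in $\mathcal G$. This proves Theorem \ref{ThOther}.

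\end{document}
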